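\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\G}{\mathbf G}
\newcommand{\BB}{\mathbb B}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\MM}{\mathbb M}
\newcommand{\TT}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ft}{\mathfrak t}
\newcommand{\AJ}{\mathrm{AJ}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\RX}{\mathrm{RX}}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newenvironment{proof}{\par\noindent{\bf Proof}: }{\hfill$\square$\par\medskip}

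\begin{document}
\title{On $p$-adic intermediate Jacobians for arbitrary reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Raskind and Xarles attached intermediate Jacobians to varieties with totally degenerate reduction over a finite extension of $\Q_p$. We define intermediate Jacobians for every smooth projective variety over $\mathbf C_p$, as commutative groups in the category of diamonds. They receive an integral Abel-Jacobi mapping that is analytic in families and refines that of Raskind and Xarles. Under a consequence of the monodromy-weight conjecture, known in the totally degenerate case and in many others, they have the same torsion as the tori of Griffiths, and a rigid analytic quotient with the same tangent space as those tori. As an example, we show that the torsion locus of Griffiths' cycle on a pencil of quintic threefolds is $p$-adically discrete.
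\end{abstract}

AMS classification: 14K30 (primary), 14C25, 14F30 and 14G22 (secondary)

\section*{Introduction}

Let $A$ be an abelian variety over a finite extension $K$ of $\Q_p$, and put $C=\mathbf C_p$. When $A$ has toric reduction, the theory of Tate, Mumford and Raynaud presents $A(C)$ as the quotient of a torus by a lattice. Fontaine ([Fo], \S 8) gave a second presentation, valid for any reduction. There is an extension of $\Q_p$-Banach spaces
$$0\to V_p(A)\to \cU\to \Lie(A)\otimes_KC\to 0$$
such that $A(C)$ is the product of $\cU/T_p(A)$ and the torsion of order prime to $p$.

Raskind and Xarles [RX] carried the first presentation over to higher cohomology. For $X$ smooth and projective over $K$ with totally degenerate reduction, they construct an analytic torus, which we denote by $J^j_{\RX}(X)$, and a mapping
$$CH^j(X)_{hom}\to J^j_{\RX}(X)(K)\otimes\Q .$$
Besser and Raskind [BR] consider motivic cohomology in the same setting. Besides the hypothesis on the reduction, the construction has three limits, all pointed out in [RX]. It does not work over $C$ (Remark 8). The mapping is not defined integrally (Remark 17(i)). The torus has dimension $h^{j,j-1}$, whereas the complex torus of Griffiths [Gr] has dimension $b_{2j-1}/2$, half the Betti number (Remark 17(ii)).

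In this paper we carry over the second presentation. Our main result (Definition 8 and Theorem 13) attaches to {\it every} smooth projective variety $X$ over $C$, and to every $j$, a commutative group $J^j(X)$ in the category of diamonds and a homomorphism
$$\AJ:CH^j(X)_{hom}\to J^j(X)(C).$$
No model of $X$ is used. The group and the mapping are functorial for correspondences and for continuous automorphisms of $C$, and $\AJ$ is analytic when the variety and the cycle move in a family. Over a finite extension of $\Q_p$ it determines the \'etale Abel-Jacobi mapping up to torsion. In the totally degenerate case the mapping of [RX] factors through it (Proposition 14). After an enlargement of $J^j(X)$ that adds no $C$-points, $\AJ$ extends to all complete extensions of $C$, and for $j=1$ and $j=\dim X$ one gets exactly the Picard and Albanese varieties (Theorem 16).

These statements are unconditional. The group takes its simplest form under a condition (W), which is implied by the monodromy-weight conjecture. It holds for totally degenerate reduction, for good reduction, for abelian varieties and for complete intersections. Under (W) we have, as in the complex case,
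$$J^j(X)(C)_{tors}=H^{2j-1}(X,\widehat\Z(j))\otimes\Q/\Z ,$$
and $J^j(X)$ has a canonical rigid analytic quotient with Lie algebra
$$H^{2j-1}_{\dR}(X)/F^j,$$
of dimension $b_{2j-1}/2$ (Theorems 10 and 11). We do not prove (W) in general. Nor is $J^j(X)$ a torus: under (W) we show that it is a rigid analytic group if and only if $H^{2j-1}(X)$ has no Hodge types other than $(j,j-1)$ and $(j-1,j)$.

The difficulty is that a variety over $C$ has no Galois group, so that there is no evident extension to attach to a cycle. We show that $H^{2j-1}(X,\Q_p(j))\otimes B_{\rm cris}^{\varphi=1}$ nevertheless carries a canonical action of a small open subgroup of ${\rm Gal}(\overline\Q_p/\Q_p)$, borrowed from any nearby variety defined over $\overline\Q_p$. This rests on Shimizu's monodromy theorem [Sh], which Betts and Stix [BS] have used in a related way near classical points. For the primes $\ell\ne p$ we use a theorem of Ito [It].

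Several of the objects below are known. When $X$ is defined over $K$ and satisfies (W), the $p$-part of $J^j(X)(C)$ is the group that Fontaine [Fo] attaches to a Galois representation, and its relation to the groups of Bloch and Kato is due to him; see also Ponsinet [Po]. The rigid quotient is built by the method of Fargues [Fa], whose analytic $p$-divisible groups have been related to the cohomology of proper varieties in [Ge] and [NSZ]. Our period structures are close to the admissible pairs of Howe and Klevdal [HK]. The formula in Theorem 13(iv) is in the spirit of Besser's description of Abel-Jacobi mappings by $p$-adic integration [Be]. What we add is the construction over $C$ with no hypothesis, the Abel-Jacobi mapping on all cycles over $C$, and its analytic properties.

The local constancy results are proved in \S 1. The groups are constructed in \S 2 and the mapping in \S 3. In \S 4 we look at a product of three elliptic curves and at the quintic threefold.

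\section{Notation and Preliminaries}

\subsection{Notation}

The letters $K$ and $L$ denote finite extensions of $\Q_p$ in $C$, with absolute Galois groups $G_K$ and $G_L$. A point is {\it algebraic} if it is defined over such a field. For a smooth projective variety $X$ over $C$ of pure dimension $d$, and $1\le j\le d$, we put
$$T=T^j(X)=\prod_\ell H^{2j-1}(X,\Z_\ell(j))/tors=T_p\times T',\qquad V=T_p[1/p],$$
where $T'$ is a free module over $\Z'=\prod_{\ell\ne p}\Z_\ell$. As in [RX], $CH^j(X)_{hom}$ is the kernel of the cycle map to $\prod_\ell H^{2j}(X,\Z_\ell(j))$.

We write $B^+=B^+_{\dR}$, $B=B^+[1/t]$ and $B_e=B_{\rm cris}^{\varphi=1}=B_{\max}^{\varphi=1}$. Sheaves on analytic spaces are taken for the v-topology [Sc3], and $\BB^+$, $\BB$, $\BB_e$ are the period sheaves corresponding to these rings. The sequence
\begin{equation}
0\to\Q_p\to\BB_e\to\BB/\BB^+\to0 \label{fund}
\end{equation}
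is exact, and so is its sequence of $C$-points. The quotient $(\BB_e\cap t^{-1}\BB^+)/\Z_p$ is $\widehat\G_m(-1)$, where $\widehat\G_m$ is the open unit disc about $1$ in $\G_m$, and its projection to $t^{-1}\BB^+/\BB^+=\G_a(-1)$ is the logarithm. See [Co] and ([FS], \S II.2). All polydiscs are closed.

\begin{lemma}
On a polydisc $U$ over $C$, every section of $\BB^+/t^2$ is constant modulo $t$. Moreover $H^0(U,\BB)=B$ and $H^0(U,\BB_e)=B_e$.
\end{lemma}

\begin{proof}
The sheaf $\BB^+/t^2$ is an extension of $\widehat\cO$ by $\widehat\cO(1)$. Its boundary map $\cO(U)\to H^1(U,\widehat\cO(1))=\Omega^1(U)$ is the derivative, up to sign, by the Poincar\'e lemma ([Sc2], \S 6). This gives the first assertion. Subtracting constants and dividing by $t$ repeatedly, we get $H^0(U,\BB^+)=B^+$, and then $H^0(U,\BB)=B$ by quasi-compactness. A section of $\BB_e\subset\BB$ is therefore a constant, and evaluating at a point shows that it lies in $B_e$.
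\end{proof}

\subsection{De Rham local systems}

Let $\LL$ be a $\Z_p$-local system on a connected smooth rigid space over $K$. If $\LL$ is de Rham at one algebraic point, then it is de Rham in the sense of Scholze, by Liu and Zhu ([LZ], Theorems 1.3 and 3.9). It then has an associated filtered bundle with integrable connection $\cD=D_{\dR}(\LL)$. The functor $D_{\dR}$ commutes with pull-back and is exact on each step of the filtration. It takes the cohomology of a smooth proper family to the Gauss-Manin connection with its Hodge filtration ([Sc2], Theorem 8.8).

The sheaf $\LL\otimes\BB$ contains the two lattices $\MM=\LL\otimes\BB^+$ and $\MM_0=(\cD\otimes\cO\BB^+_{\dR})^{\nabla=0}$. Pro-\'etale locally, $\cO\BB^+_{\dR}$ is a power series ring over $\BB^+$. Setting the variables equal to zero gives a homomorphism $\lambda:\cO\to\BB^+$ lifting $\cO\to\widehat\cO$, and identifications
\begin{equation}
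\MM_0=\cD\otimes_\lambda\BB^+,\qquad \MM=\sum_i F^i\cD\otimes_\lambda t^{-i}\BB^+, \label{lat}
\end{equation}
which are natural in $\LL$ ([Sc2], Proposition 6.10 and \S 7).

\subsection{Local constancy}

By a {\it germ of Galois action} we mean an action of some $G_L$, two actions being identified if they agree on an open subgroup. An element is {\it invariant} if some $G_L$ fixes it.

\begin{definition}
A {\rm de Rham module} is a finite free $B_e$-module $W$ with a germ of semilinear Galois action, such that $W\otimes_{B_e}B$ is spanned by invariant elements. Their $B^+$-span is a lattice $\Xi(W)$. We write $P(W)$ for the invariant elements of $W$, and $\Phi(W)$ for the group of classes of extensions of $B_e$ by $W$ that are de Rham modules.
\end{definition}

The functor $\Xi$ is exact. Since $B_e\otimes_{\Q_p}L\to B$ is injective, $W^{G_L}\otimes L$ embeds in $(W\otimes B)^{G_L}$. Hence $\dim_{\Q_p}P(W)\le{\rm rank}\,W$.

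\begin{lemma}
Let $W=V_0\otimes B_e$, where $V_0$ is a de Rham representation of $G_K$. Then $\Phi(W)$ is the increasing union of the spaces $H^1_g(L,V_0)/H^1_e(L,V_0)$. If $V_0\cong V_0^\vee(1)$, then $\dim\Phi(W)=2\dim P(W)$.
\end{lemma}

\begin{proof}
Tensoring with $B_e$ maps $H^1_g(L,V_0)$ to $\Phi(W)$. An extension that splits over an open subgroup splits, by averaging, so the kernel is $H^1_e(L,V_0)$.

Given an extension $W'$, choose lifts $x\in W'$ and $y\in(W'\otimes B)^{G_L}$ of $1$, for $L$ large. By (\ref{fund}) we can change $x$ so that $x-y\in V_0\otimes B^+$. Then $\sigma x-x=\sigma(x-y)-(x-y)$ is a continuous cocycle with values in $W\cap(V_0\otimes B^+)=V_0$. So $V_0+\Q_px$ is a representation whose tensor product with $B_e$ is $W'$, and it is de Rham. This proves the first assertion.

By ([BK], Proposition 3.8 and Corollary 3.8.4), $H^1_f/H^1_e$ has the dimension of $(V_0\otimes B_e)^{G_L}$, and $H^1_g/H^1_f$ has that of $(V_0^\vee(1)\otimes B_e)^{G_L}$. The second assertion follows.
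\end{proof}

Let $S$ be a smooth variety over $\Q_p$, not necessarily geometrically connected, and let $s\in S(C)$. A {\it small disc at $s$} is an open subspace $U\subset S_L^{an}$, for some $L$, that is isomorphic to a polydisc over $L$ and has $s\in U(C)$. The spaces $U_C$ form a basis of neighbourhoods of $s$ in $S_C^{an}$. Indeed, \'etale coordinates identify a neighbourhood of $s$ with a polydisc. Its centre can be moved to an algebraic point, because $\overline\Q_p$ is dense in $C$. The Taylor coefficients of the inverse of the coordinate map then lie in the field of definition of that point.

\begin{proposition}
Let $\LL$ be a de Rham $\Z_p$-local system on $S$. If $U$ is a sufficiently small disc at $s$, then $W=H^0(U_C,\LL\otimes\BB_e)$ is a de Rham module, and on $U_C$ we have
$$W\otimes_{B_e}\BB_e=\LL\otimes\BB_e,\qquad \Xi(W)\otimes_{B^+}\BB^+=\MM_0 .$$
\end{proposition}

\begin{proof}
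By the $p$-adic Cauchy theorem over $C$, the bundle $\cD$ has a horizontal basis on $U_C$ for some small disc $U$. Taylor expansion at an $L$-point shows that it has one on $U$. Identify $U$ with the unit polydisc. After enlarging $L$ and translating, all coordinates of $s$ are units, so $s$ lies in the torus $U^*=\{|T_i|=1\text{ for all }i\}$.

Let $\widetilde U\to U^*_C$ be the universal pro-finite \'etale covering. Shimizu's theorem ([Sh], Theorem 1.9) says that a de Rham local system on $U^*$ whose connection has a horizontal basis becomes horizontal semi-stable after a finite extension of $L$. This means that there are a $(\varphi,N)$-module $D$ over the maximal unramified subfield $L_0$ of $L$ and an isomorphism
$$D\otimes_{L_0}\BB_{\rm st}(\widetilde U)\cong\LL(\widetilde U)\otimes\BB_{\rm st}(\widetilde U)$$
compatible with $\varphi$, $N$ and the fundamental group. Here $\BB_{\rm st}=\BB_{\max}\otimes_{B_{\max}}B_{\rm st}$. The module $W_0=(D\otimes B_{\rm st})^{\varphi=1,N=0}$ is free over $B_e$, and $W_0\otimes_{B_e}B_{\rm st}=D\otimes B_{\rm st}$ ([FF], Chapter 10). Taking the part of the isomorphism where $\varphi=1$ and $N=0$, and descending, we obtain $W_0\otimes\BB_e\cong\LL\otimes\BB_e$ on $U_C^*$.

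Now replace $U$ by any small disc at $s$ inside $U^*$. Lemma 1 gives $W=W_0$, and hence the first equality. It also gives
$$(W\otimes B)^{G_L}=H^0(U,\LL\otimes\BB)=\cD(U)^{\nabla=0}.$$
A horizontal basis of $\cD$ is a basis of $\MM_0$. So $W$ is a de Rham module and the second equality holds.
\end{proof}

By a {\it family} we mean, unless we say otherwise, a smooth projective morphism $f:\cX\to S$ with $S$ as above. We write $\TT=\TT_p\times\TT'$ for the local system on $S$ with fibres $T^j(\cX_s)$.

\begin{proposition}
If $U$ is a sufficiently small disc at $s$, then $\TT'$ is constant on $U_C$, and so is every extension of $\Z'$ by $\TT'$.
\end{proposition}

\begin{proof}
Ito proves ([It], Theorem 1.2) that a closed subvariety of a projective variety over $C$ has an analytic neighbourhood with the same cohomology with coefficients in $\Z/n$, for all $n$ prime to $p$ at once. Take $S$ affine and apply this to $\cX_s$ in a compactification of $\cX_C$. As $f$ is proper, the neighbourhood contains $f^{-1}(U_C)$ for $U$ small. Thus every element of the stalk of $R^{2j-1}f_*\Z/n$ at $s$ extends to a section on the connected space $U_C$. These sheaves are therefore constant there, and so is $\TT'$. The last assertion holds because $H^1(U_C,\Z/n)=0$ for $n$ prime to $p$.
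\end{proof}

\section{$p$-adic Intermediate Jacobians}

The torus of Griffiths is a group of extensions of mixed Hodge structures. We imitate this description, using the following objects.

\begin{definition}
A {\rm period structure} $H$ consists of a finite free $\Z_p$-module $T_p$, a structure of de Rham module on $W=T_p\otimes B_e$, and a finite free $\Z'$-module $T'$ with a germ of continuous Galois action. Morphisms are pairs of linear maps that respect the germs of Galois action. We put $M=T_p\otimes B^+$, $\Xi=\Xi(W)$ and
$$\ft=(\Xi+M)/M .$$
An extension $0\to H\to E\to\widehat\Z\to0$ is {\rm strict} if $M(E)\cap\Xi(E)$ contains a lift of $1$.
\end{definition}

The Galois action on $W$ need not preserve $T_p$. A Galois representation on a finite free $\widehat\Z$-module that is de Rham at $p$ gives a period structure for which it does. We use the letter $\ft$ also for the sheaf $\ft\otimes_{B^+}\BB^+$.

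\begin{proposition}
For $X$ smooth and projective over $C$, the group $T^j(X)$ has a canonical period structure, functorial for correspondences. We have $\ft/t\ft=H^{2j-1}_{\dR}(X)/F^j$ and
$$\ft\cong\bigoplus_{a<j}\,(B^+/t^{\,j-a})^{h^{a,2j-1-a}} .$$
\end{proposition}

\begin{proof}
The variety $X$ is defined over a smooth finitely generated $\Q_p$-subalgebra $R$ of $C$. So it is the fibre of a family at a point $s$. Take $U$ as in Propositions 4 and 5. Evaluation at $s$ gives
$$H^0(U_C,\TT_p\otimes\BB_e)=T_p\otimes B_e,\qquad H^0(U_C,\TT')=T',$$
and $G_L$ acts on the left hand sides. The germs of these actions do not change when we shrink $U$. Nor do they change when we pull the family back along a morphism $(S',s')\to(S,s)$, since some small disc at $s'$ maps into $U$. Two families with fibre $X$ have a common pull-back to ${\rm Spec}\,R$ for $R$ large, so the structure is canonical. A correspondence is also defined over some $R$, where it induces a morphism of local systems. The formulas for $\ft$ follow from Proposition 4 and (\ref{lat}), since the twist makes $F^i\cD$ equal to $F^{i+j}H^{2j-1}_{\dR}$.
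\end{proof}

For an algebraic point $x$ of $U$, we call $\cX_x$ a {\it nearby fibre}. Evaluation at $x$ identifies $W$ and $T'$, together with their germs of Galois action, with the corresponding modules of $\cX_x$.

Let $H$ be any period structure, and write $P=P(W)$, $\Phi=\Phi(W)$ and $V=T_p[1/p]$. Let $\cU\subset W\otimes\BB_e$ be the inverse image of $\ft\subset T_p\otimes\BB/\BB^+$. By (\ref{fund}) there is an exact sequence
\begin{equation}
0\to V\to\cU\to\ft\to0. \label{U}
\end{equation}
Thus $\cU$ is a Banach-Colmez space, and in particular a diamond. Its $C$-points are $W\cap(\Xi+M)$, and they include $P$.

For an extension $W'$ of $B_e$ by $W$ in de Rham modules, let $\cU(W')$ be the sheaf of sections of $W'\otimes\BB_e$ that lift $1$ and lie in
\begin{equation}
\Xi(W')\otimes\BB^++T_p\otimes\BB^+ . \label{cond}
\end{equation}
This is a torsor under $\cU$. It has a $C$-point: if $x\in W'$ and $y\in\Xi(W')$ lift $1$, then by (\ref{fund}) we can change $x$ so that $x-y\in M$. The automorphisms of the extension $W'$ form the group $P$, which acts on $\cU(W')$ by translations. Hence the quotient $\cU(W')/(T_p+P)$ depends only on the class of $W'$, up to canonical isomorphism. Here $T_p$ and $P$ have their $p$-adic topologies.

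\begin{definition}
We put $J(H)=J_p(H)\times J'(H)$, where
$$J_p(H)=\coprod_{[W']\in\Phi}\cU(W')/(T_p+P),\qquad J'(H)=\varinjlim_LH^1(L,T').$$
The group law on $J_p(H)$ is given by the Baer sum, and $J'(H)$ is discrete. The {\rm $j$-th intermediate Jacobian} of $X$ is $J^j(X)=J(T^j(X))$. We denote its factors by $J_p$ and $J'$.
\end{definition}

The quotient of a diamond by a free action of a locally profinite group is a diamond ([Sc3], \S\S 10--11), so $J(H)$ is a diamond. It is functorial in $H$, by push-out.

The $C$-points of $J(H)$ form the group of classes of strict extensions $E$ of $\widehat\Z$ by $H$. This is clear away from $p$. At $p$, put $W'=E_p\otimes B_e$ and let $x\in E_p$ be a lift of $1$. It is unique modulo $T_p$, and $E$ is strict exactly when $x$ lies in (\ref{cond}). Conversely a pair $(W',x)$ gives $E_p=T_p+\Z_px$.

The definition also makes sense in a family. Let $U$ be a small disc as in Propositions 4 and 5. The modules $W$, $P$, $\Phi$ and the group $J'$ are the same for all fibres over $U(C)$. Replacing $T_p$ by the local system $\TT_p\subset W\otimes\BB_e$ in (\ref{cond}) and in Definition 8, we get a sheaf of groups $\cJ$ on $U_C$. Its fibre at each $u\in U(C)$ is $J^j(\cX_u)$.

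We now consider the following condition on $X$ and $j$:
\begin{center}
(W)\qquad neither $W$ nor $T'$ has a nonzero invariant element.
\end{center}

\begin{lemma}
Condition {\rm(W)} holds if $H^{2j-1}$ of one nearby fibre satisfies the monodromy-weight conjecture for all $\ell$, including $\ell=p$. In particular it holds if $j=1$ or $j=d$, if $X$ is an abelian variety, if $X$ is a complete intersection in projective space, if $X$ has a smooth projective model over $\cO_C$, or if $X$ comes from a variety over $K$ with totally degenerate reduction.
\end{lemma}

\begin{proof}
An invariant element gives a vector of weight $0$, killed by $N$, in the Weil-Deligne representation attached to $H^{2j-1}(\cX_{\bar x},\Q_\ell(j))$. The conjecture implies that $\ker N$ has weights at most $-1$.

In each case listed we can choose a family whose nearby fibres are of the same kind. For good reduction, descend the model to a finitely generated $\Z_p$-subalgebra of $\cO_C$; in the last case take $S={\rm Spec}\,K$. For abelian varieties, and hence for $j=1,d$, the conjecture is due to Grothendieck and, at $p$, to Coleman and Iovita [CI]. For complete intersections it is proved in [Sc1] and [BKV]. For good reduction it is the Weil conjecture in its $\ell$-adic and crystalline forms. The last case is ([RX], Proposition 2 and Theorem 3).
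\end{proof}

\begin{theorem}
Let $X$ be smooth and projective over $C$.
\begin{itemize}
\item[(i)] The subgroup $\cU/(T_p+P)$ is open in $J_p$. The quotient $\Phi$ is a $\Q_p$-vector space of dimension $2\dim P\le 2b_{2j-1}$.
\item[(ii)] Under {\rm(W)} we have $J_p=\cU/T_p$, an exact sequence
$$0\to V/T_p\to J_p\to\ft\to0,$$
and $J^j(X)(C)_{tors}=T\otimes\Q/\Z$.
\end{itemize}
\end{theorem}

\begin{proof}
The representation $V_0=H^{2j-1}(\cX_{\bar x},\Q_p(j))$ of a nearby fibre satisfies $V_0\cong V_0^\vee(1)$, by Poincar\'e duality and the hard Lefschetz theorem. So (i) follows from Lemma 3.

Under (W) we get $P=\Phi=0$, and the sequence comes from (\ref{U}). As $\ft$ is uniquely divisible, the torsion of $J_p$ is $V/T_p$. Since $T'$ has no invariants, the $n$-torsion of $H^1(L,T')$ is $(T'/n)^{G_L}$. So the $n$-torsion of $J'$ is $T'/n$.
\end{proof}

Under (W) we write $\log$ for the composite
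$$J^j(X)\to J_p\to\ft\to\ft/t\ft=(H^{2j-1}_{\dR}(X)/F^j)\otimes\G_a .$$

\begin{theorem}
Assume {\rm(W)}.
\begin{itemize}
\item[(i)] The group $J^j(X)$ has a canonical quotient $J^j_{\rig}(X)$ which is a smooth rigid analytic group, and on which $\log$ is \'etale. Its Lie algebra is $H^{2j-1}_{\dR}(X)/F^j$. If $X$ is defined over $K$, then so is $J^j_{\rig}(X)$.
\item[(ii)] The group $J^j(X)$ is itself a rigid analytic group if and only if $h^{a,2j-1-a}=0$ for all $a\le j-2$. In that case $J^j(X)=J^j_{\rig}(X)$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Let $V_1\subset V$ be the smallest $\Q_p$-subspace such that the image of $t\Xi$ in $V\otimes B/B^+$ lies in $V_1\otimes B/B^+$. Let $\Lambda$ be the image of $T_p$ in $V/V_1$. Then $\cU$ maps to $\Lambda\otimes(\BB_e\cap t^{-1}\BB^+)$, so $J_p$ maps to $\Lambda(-1)\otimes\widehat\G_m$. The induced map $\ft\to\Lambda(-1)\otimes\G_a$ is $\BB^+$-linear, and so factors through a $C$-linear map $\alpha$ on $\ft/t\ft$. We obtain a homomorphism
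$$J_p\to J_{p,\rig}:=(\ft/t\ft)\times_{\Lambda(-1)\otimes\G_a}(\Lambda(-1)\otimes\widehat\G_m).$$
The target is a separated rigid analytic group, \'etale over $\ft/t\ft$ with kernel $\Lambda\otimes\Q_p/\Z_p$. The homomorphism is surjective, because it is so on this kernel and on the quotient. Put $J^j_{\rig}(X)=J_{p,\rig}\times J'$.

Suppose that $X$ is defined over $K$. Fargues ([Fa], Th\'eor\`eme 0.1) attaches a rigid analytic group over $K$ to any Galois lattice $\Lambda$ with a Galois equivariant map from a finite dimensional $K$-vector space to $\Lambda(-1)\otimes C$. Over $C$ it is the fibre product above. This applies to $\alpha$. Finally, $J'$ is a discrete $G_K$-module.

(ii) The condition says that $t\ft=0$. If it holds, then $V_1=0$ and $J_p=J_{p,\rig}$. If it fails, there is a surjection $\ft\to\BB^+/t^2$. Let $\psi:J_p\to\G_a$ be the composite of $J_p\to\ft$, this surjection and reduction modulo $t$. Suppose that $J^j(X)$, and hence its open subgroup $J_p$, is a rigid analytic group. It is then smooth, so $0$ has a neighbourhood $D$ in $J_p$ that is a polydisc. By Lemma 1, $\psi$ vanishes on $D$. Choose $u\in\cU(C)$ with $\psi(u)\neq0$. The map $\Z_p\to J_p$ given by $c\mapsto cu$ is continuous, so $p^ku$ lies in $D$ for large $k$. This contradicts $\psi(p^ku)=p^k\psi(u)\ne0$.
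\end{proof}

By transport of structure, a continuous automorphism $\sigma$ of $C$ carries $J^j(X)$ to $J^j(X^\sigma)$. If $X$ is defined over a closed subfield $F$ of $C$, we may therefore define $J^j(X)(F)$ as the subgroup of $J^j(X)(C)$ fixed by all such $\sigma$ that fix $F$.

\begin{proposition}
Let $X$ be defined over $L$, and put $H^1_g(L,T)=H^1_g(L,T_p)\times H^1(L,T')$. There is a natural homomorphism
$$H^1_g(L,T)\to J^j(X)(L)$$
with torsion kernel. Under {\rm(W)} it is bijective, and $\log$ induces an isomorphism $J_p(L)\otimes\Q\cong H^{2j-1}_{\dR}(X/L)/F^j$, inverse to the exponential of Bloch and Kato.
\end{proposition}

\begin{proof}
A class in $H^1_g(L,T)$ is an extension of Galois modules that is de Rham at $p$. The corresponding extension of period structures is strict by (\ref{lat}), since $1$ lifts to $F^0D_{\dR}$. It is trivial exactly when the class dies over a finite extension of $L$, and such a class is torsion.

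Assume (W). Then $T$ has no invariants. Inflation and restriction show that the map is injective, and that $(J')^{G_L}=H^1(L,T')$. Let $u\in\cU(C)$ be fixed by $G_L$ modulo $T_p$. Then $T_p+\Z_p(u,1)\subset W\oplus B_e$ is a de Rham representation of $G_L$ whose class maps to $u$. This proves surjectivity.

By Lemma 3, $H^1_g(L,V)=H^1_e(L,V)$. The exponential $D_{\dR}(V)/F^0\to H^1_e(L,V)$ is the boundary map of (\ref{fund}) tensored with $V$, and it is bijective since $P=0$. It sends $y$ to the cocycle $\sigma u-u$, where $u\in W$ is congruent to $y$ modulo $M$. This $u$ lies in $\cU(C)$, and $\log u=y$.
\end{proof}

Since $\log$ factors through $J^j_{\rig}(X)$, passing to the rigid quotient loses only torsion on $L$-points.

\section{The Abel-Jacobi mapping}

Let $z\in CH^j(X)_{hom}$. Choose a family over a connected base $S$, a class $\cZ\in CH^j(\cX)$ and a point $s\in S(C)$ with $(\cX_s,\cZ_s)=(X,z)$. For each $\ell$, the class of $\cZ$ in $H^0(S,R^{2j}f_*\Z_\ell(j))$ is zero, because it is zero at $s$. The Leray spectral sequence in continuous \'etale cohomology then gives a class in $H^1(S,\TT)$, that is, an extension
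$$0\to\TT\to\EE\to\widehat\Z\to0 .$$
Its formation commutes with pull-back. At an algebraic point it is the \'etale Abel-Jacobi class, which is de Rham at $p$ ([RX], Theorem 13; [NN], Theorem B). By \S 1.2, $\EE_p$ is de Rham. Propositions 4 and 5 now make $\EE_s$ an extension of period structures.

Put $\cE=D_{\dR}(\EE_p)$. On a small disc $U$ choose a lift $e_F\in F^0\cE(U)$ of $1$. By (\ref{lat}), the local section $e_F\otimes1$ lies in both $\MM(\EE_p)$ and $\MM_0(\EE_p)$. Hence $\EE_s$ is strict. We define $\AJ(z)$ to be its class in $J^j(X)(C)$.

\begin{theorem}
For every smooth projective $X$ over $C$, this defines a homomorphism
$$\AJ:CH^j(X)_{hom}\to J^j(X)(C)$$
with the following properties.
\begin{itemize}
\item[(i)] It commutes with correspondences and with continuous automorphisms of $C$. In particular, if $X$ and $z$ are defined over a closed subfield $F$, then $\AJ(z)\in J^j(X)(F)$.
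\item[(ii)] If $X$ and $z$ are defined over $L$, then $\AJ(z)$ is the image of the \'etale Abel-Jacobi class of $z$ under the map of Proposition 12.
\item[(iii)] For $(\cX,\cZ)$ as above and a sufficiently small disc $U$ at any $s\in S(C)$, there is a section $\nu$ of $\cJ$ over $U_C$ with $\nu(u)=\AJ(\cZ_u)$ for all $u\in U(C)$.
\item[(iv)] Assume that $\cX_s$ satisfies {\rm(W)}. Then there is a horizontal lift $e\in\cE(U)$ of $1$ such that
$$\log\AJ(\cZ_u)=(e_F-e)(u)\bmod F^j\qquad(u\in U(C)).$$
Moreover, $\AJ(\cZ_s)$ is uniquely determined by {\rm(ii)} and {\rm(iii)}.
\end{itemize}
\end{theorem}

\begin{proof}
Two choices of $(\cX,\cZ,s)$ have a common pull-back to the spectrum of a smooth subalgebra of $C$, since a rational equivalence is defined over such a subalgebra. As in Proposition 7, pull-back does not change the period structure on $\EE_s$. So $\AJ$ is well defined. The class of $\EE$ is additive in $\cZ$ and compatible with correspondences over $S$. This shows that $\AJ$ is a homomorphism and, with transport of structure, proves (i). For (ii), take $S={\rm Spec}\,L$.

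For (iii), take $U$ so that Propositions 4 and 5 apply to $\TT$ and to $\EE$, and put $W'=H^0(U_C,\EE_p\otimes\BB_e)$. Let $x$ be a local lift of $1$ to $\EE_p\subset W'\otimes\BB_e$. Then
$$e_F\otimes1\in\Xi(W')\otimes\BB^+,\qquad x-e_F\otimes1\in\TT_p\otimes\BB^+ .$$
So $x$ is a local section of the relative sheaf $\cU(W')$. It is unique modulo $\TT_p$, and therefore defines a global section of the $p$-part of $\cJ$. The prime-to-$p$ part of $\EE$ is constant on $U_C$, and defines a constant section of $J'$. The resulting section $\nu$ has the required values, because $U$ is a small disc at each of its $C$-points.

Under (W), the extension $W'$ has a unique invariant lift $e$ of $1$. By uniqueness $e$ is fixed by $G_L$, so it is a horizontal section of $\cE$ on $U$. The $p$-part of $\nu$ is $x-e$ modulo $\TT_p$. Its image in $\ft=(\MM_0+\MM)/\MM$ is $(e_F-e)\otimes1$, and reducing modulo $t$ gives the formula.

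For uniqueness, it is enough to show that a section of $\cJ$ on $U_C$ that vanishes at all algebraic points is zero. By (\ref{lat}), the sheaves $t^k\ft/t^{k+1}\ft$ are locally free $\widehat\cO$-modules. A nonzero section of such a module is nonzero at every point of some nonempty open set, and so at an algebraic point. Hence our section maps to zero in $\ft$. It is then a section of the locally constant sheaf $(\TT_p\otimes\Q_p/\Z_p)\times J'$ that vanishes at a point, and $U_C$ is connected.
\end{proof}

A smooth projective morphism to a smooth variety over $C$, with a cycle on it, is Zariski locally pulled back from a family over $\Q_p$. So (iii) applies to it as well. For a product $X\times S$ the sheaf $\cJ$ is constant, and $\nu$ is a morphism from a neighbourhood of $s$ to $J^j(X)$.

We next compare $\AJ$ with the mappings that were known before. Let $A$ be an abelian variety or a proper analytic torus over $C$. Let $D\subset A$ be an open subgroup that the logarithm identifies with a polydisc, and put $A^{tt}=\bigcup_n[n]^{-1}D$. This open subgroup does not depend on $D$, and the logarithm makes it an extension of $\Lie(A)\otimes\G_a$ by $A_{tors}$. We have $A^{tt}(C)=A(C)$. This follows from Raynaud's uniformization, because $C$ has value group $\Q$ and residue field $\overline{\mathbf F}_p$.

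\begin{proposition}
Let $X$ have totally degenerate reduction over $K$. There is a surjection $\rho:J^j(X)(C)\to J^j_{\RX}(X)(C)\otimes\Q$ such that $\rho\circ\AJ$ agrees on $CH^j(X)_{hom}$ with the mapping of {\rm[RX]}.
\end{proposition}

\begin{proof}
Condition (W) holds by Lemma 9. Let $M_\bullet$ be the monodromy filtration of [RX] on $V$. The rational $p$-adic Tate module of $A=J^j_{\RX}(X)$ is $M_1/M_{-3}$. Over a finite extension of $K$, the quotient $V/M_1$ is a successive extension of representations $\Q_p(r)$ with $r<0$. So we have a surjection
$$D_{\dR}(V)/F^0=D_{\dR}(M_1)/F^0\to D_{\dR}(M_1/M_{-3})/F^0=\Lie(A).$$
Let $\rho$ be the composite of $\log$, this surjection, and the isomorphism $\Lie(A)\otimes C\cong A(C)\otimes\Q$.

The mapping of ([RX], Definition 15) lifts the \'etale Abel-Jacobi class to $H^1_g(K,M_1)$ and projects it to $H^1_g(K,M_1/M_{-3})=A(K)\otimes\Q$. The primes $\ell\neq p$ contribute nothing to this rational group. Under $A(K)\otimes\Q=\Lie(A)$, the last identification is the exponential ([RX], Lemma 11; [BK], Example 3.10.1). The result now follows from Theorem 13(ii), Proposition 12 and the naturality of the exponential.
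\end{proof}

For an abelian variety $A$ over $C$ of dimension $g$, the Tate module $TA=T^g(A)$ is a period structure. Put $\kappa(a)=\AJ([a]-[0])$. In a family, the extension $\EE$ that defines $\kappa$ is the Kummer extension of the section $a$.

\begin{proposition}
The map $\kappa$ is induced by an isomorphism of rigid analytic groups $A^{tt}\cong J(TA)$.
\end{proposition}

\begin{proof}
By Lemma 9 and Theorem 11, $J(TA)$ is a separated rigid analytic group. For a nearby fibre $A_x$, the group $H^1(L,T')$ is the finite prime-to-$p$ part of $A_x(L)$, by Tate duality. So $J'$ is torsion, and Theorem 10 makes $J(TA)$ an extension of $\Lie(A)\otimes\G_a$ by $A_{tors}$.

The Kummer class of a section killed by $n$ is its boundary for the sequence $0\to\TT\to\TT\to\TT/n\to0$. Hence $\kappa$ is the identity on $A_{tors}$. Next, $\log\kappa(a)=\log_A(a)$. If $(A,a)$ is defined over some $L$, this follows from Proposition 12 and ([BK], Example 3.10.1). In general, put $(A,a)$ in a family. Both sides are continuous on a small disc, the left one by Theorem 13(iv), and they agree at the algebraic points, which are dense.

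It remains to show that $\kappa$ comes from a morphism on $A^{tt}$. Such a morphism is determined by its values on $C$-points. It is therefore a homomorphism, and the five lemma shows that it is an isomorphism.

Apply Theorem 13 to the diagonal section of $A\times A\to A$. For $D$ small we get a splitting $e$ of $\EE_p\otimes\BB_e$ on $D$, and a morphism on $D$ that induces $\kappa$. Its $J'$-component is constant, hence zero. As $J'$ has no $p$-torsion, the $J'$-component of $\kappa$ also vanishes on $D_k=[p^k]^{-1}D$. The extension $[p^k]^*\EE_p$ is the push-out of $\EE_p$ by $p^k$, so the two local systems are isomorphic after inverting $p$. Thus $e$ gives a splitting $e_k$ of $\EE_p\otimes\BB_e$ on $D_k$. At each $C$-point this is the invariant splitting, since the isomorphism is defined in a family over $\Q_p$. The formula $x-e_k$ of the proof of Theorem 13 now defines a morphism $D_k\to J_p$ that induces $\kappa$. These morphisms glue. Finally, $A^{tt}$ is the product of $\bigcup_kD_k$ and a discrete group.
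\end{proof}

We have $T^1(X)=T{\rm Pic}^0(X)$ and $T^d(X)=T{\rm Alb}(X)$, also in families, and in these degrees the \'etale Abel-Jacobi class is the Kummer class of the classical Abel-Jacobi image. Hence $J^1(X)={\rm Pic}^0(X)^{tt}$ and $J^d(X)={\rm Alb}(X)^{tt}$, and $\AJ$ is the classical mapping.

To reach points over fields larger than $C$, we glue in an abelian variety. Fix an isomorphism of $C$ with the field of complex numbers. Let $A$ be the image of the group $CH^j(X)_{alg}$ of algebraically trivial cycles in the torus of Griffiths. It is an abelian variety, and the homomorphism $\beta:CH^j(X)_{alg}\to A(C)$ is regular: a family of cycles over a smooth variety gives a morphism to $A$ (see [Li], [ACV]).

There are a smooth projective curve $Z$, possibly disconnected, and a correspondence $\Gamma$ that induces a surjection ${\rm Jac}(Z)\to A$. The kernel is the closure of its torsion points, which are determined by $\Gamma_*:T^1(Z)\to T^j(X)$. So $A$ does not depend on the chosen isomorphism of fields. The map $T^1(Z)\to TA$ has finite cokernel, and both it and $\Gamma_*$ are morphisms of period structures. Hence so is the inclusion $TA\subset T^j(X)$. By Proposition 15 we get a homomorphism $i:A^{tt}\to J^j(X)$.

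Every algebraically trivial cycle is the image of a divisor of degree zero on some curve under some correspondence. So Theorem 13(i) gives
\begin{equation}
\AJ=i\circ\beta\quad\text{on }CH^j(X)_{alg}. \label{alg}
\end{equation}
Let $\overline J{}^j(X)$ be the quotient of the sheaf $J^j(X)\times A$ by $A^{tt}$, embedded by $a\mapsto(i(a),-a)$.

\begin{theorem}
The group $J^j(X)$ is open in $\overline J{}^j(X)$ and has the same $C$-points. We have $\overline J{}^1(X)={\rm Pic}^0(X)$ and $\overline J{}^d(X)={\rm Alb}(X)$. For a family $\cZ$ of homologically trivial cycles on $X$ over a smooth $C$-variety $S$, the map $s\mapsto\AJ(\cZ_s)$ is induced by a morphism $S^{an}\to\overline J{}^j(X)$. For every complete extension $C'$ of $C$, the mapping $\AJ$ extends naturally to
$$CH^j(X_{C'})_{hom}\to\overline J{}^j(X)(C').$$
\end{theorem}

\begin{proof}
The inverse image of $J^j(X)$ in $J^j(X)\times A$ is the open subgroup $J^j(X)\times A^{tt}$, and the quotient is $A/A^{tt}$. The fibre of $A$ over a $C$-point of this quotient is a nonempty open subspace, so it contains a point of $A(C)=A^{tt}(C)$. This proves the first assertion. The second holds because $i$ is an isomorphism for $j=1,d$.

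Take $S$ connected and choose $s_0\in S(C)$. The required morphism is
$$s\mapsto(\AJ(\cZ_{s_0}),\ \beta(\cZ_s-\cZ_{s_0})).$$
By (\ref{alg}) it has the right values and does not depend on $s_0$. It is therefore additive in $\cZ$ and compatible with pull-back. A cycle over $C'$ is defined over a smooth finitely generated $C$-subalgebra $R$ of $C'$, and we evaluate the morphism at the given $C'$-point of ${\rm Spec}\,R$. The result does not change when $R$ is enlarged.
\end{proof}

\section{Two Examples}

\subsection{Product of Three Elliptic Curves}

Let $X=E_1\times E_2\times E_3$, where the $E_i$ are any elliptic curves over $C$. Condition (W) holds, $h^{1,2}=9$ and $h^{0,3}=1$. So the $p$-part of $J^2(X)$ is an extension
$$0\to(\Q_p/\Z_p)^{20}\to J_p\to\G_a^9\times\BB^+/t^2\to0 .$$
It is not a rigid analytic group, and $J^2_{\rig}(X)$ has dimension $10$.

Suppose that the $E_i$ are Tate curves over $K$. Then $J^2_{\RX}(X)$ has dimension $9$, and the missing piece of cohomology is $M_{-3}\cong\Q_p(2)$ ([RX], \S 4.2). In $J_p$ this piece gives the subgroup
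$$(\BB^+_{\max})^{\varphi=p^2}/\Z_pt^2,$$
which is killed by $\rho$ and accounts for the tenth dimension. It plays the role of $\mathbf C/(2\pi i)^2\Z$. By the argument of Proposition 12, its group of $K$-points is $H^1(K,\Z_p(2))$. This is the group that ([RX], Remark 17(ii)) relates to $K_3(K)$.

\subsection{The Quintic Threefold}

Let $Y$ be the Fermat quintic fourfold over a field $K$ containing a primitive fifth root of unity $\zeta$. It contains the disjoint planes
$$\Pi_k:\quad x_0+\zeta^kx_1=x_2+\zeta^kx_3=x_4+\zeta^kx_5=0\qquad(k=0,1).$$
The class of $\Pi_0-\Pi_1$ is primitive, and it is nonzero because $\Pi_0^2=13$. Let $\cX\to S\subset\mathbf P^1_K$ be the smooth part of a Lefschetz pencil of hyperplane sections of $Y$, and let $\cZ$ be the pull-back of $\Pi_0-\Pi_1$. Each $\cZ_s$ is the class of a difference of two lines, and is homologically trivial.

The geometric monodromy of $\TT_p[1/p]$ is absolutely irreducible, of rank $204$. The primitive cohomology of $Y$ in degree $4$ injects into $H^1(S_{\overline K},\TT_p[1/p])$. These are the facts behind Griffiths' theorem on this cycle ([Gr]; [Ka]). Every fibre satisfies (W), and $J^2_{\rig}(\cX_s)$ has dimension $102$.

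\begin{proposition}
The set of $s\in S(C)$ at which $\AJ(\cZ_s)$ is torsion has no accumulation point in $S(C)$, and consists of algebraic points.
\end{proposition}

\begin{proof}
By Theorem 13(iv), on a small disc $U$ at any point of $S(C)$ this set lies in the zero locus of the section $e_F-e$ of $\cD/F^0$, where $\cD=D_{\dR}(\TT_p)$. The section is defined over a finite extension of $K$. If it is nonzero, it has finitely many zeros, all algebraic. Suppose that it is zero, so that the horizontal section $e$ lies in $F^0\cE(U)$.

By ([DLLZ], Theorem 1.1 and \S 4.1), $\cD$ and $\cE$ come functorially from algebraic filtered connections on $S$, the first being the Gauss-Manin connection, and
$$H^0(S_{\overline K},\EE_p)\otimes B\cong H^0_{\dR}(S,\cE)\otimes_KB .$$
Put $\cN_0=F^0\cE$, and let $\cN_{k+1}$ be the kernel of the $\cO$-linear map $\cN_k\to(\cE/\cN_k)\otimes\Omega^1$ induced by $\nabla$. These are algebraic subbundles, and each contains $e$ over $U$. They stabilize at a subbundle $\cN$ preserved by $\nabla$. Since $\cD$ is irreducible and $F^0\cD\neq\cD$, we have $\cN\cap\cD=0$. So $\cN\to\cO$ is a nonzero horizontal injection, hence an isomorphism.

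It follows that $H^0(S_{\overline K},\EE_p)\ne0$. As $\TT_p$ has no geometric invariants, $\EE_p[1/p]$ splits on $S_{\overline K}$. But its class is the image of that of $\Pi_0-\Pi_1$, which is nonzero.
\end{proof}

In particular, the parameters at which the difference of the two lines is torsion in the Chow group are closed and discrete in $S(C)$. The proof needs the Abel-Jacobi mapping near transcendental points, since these could be accumulation points. Results of the same kind were obtained by Lawrence and Zannier [LaZ] for sections of abelian schemes, and by Maulik and Poonen [MP] for jumps of the Picard number.

\bigskip
\centerline{\bf References}

\begin{itemize}
\item[{\bf [ACV]}] J. Achter, S. Casalaina-Martin and C. Vial, Distinguished models of intermediate Jacobians, J. Inst. Math. Jussieu 19 (2020).
\item[{\bf [Be]}] A. Besser, A generalization of Coleman's $p$-adic integration theory, Invent. Math. 142 (2000).
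\item[{\bf [BR]}] A. Besser and W. Raskind, Toric regulators, arXiv:1910.06877.
\item[{\bf [BS]}] L. A. Betts and J. Stix, Galois sections and $p$-adic period mappings, arXiv:2204.13674.
\item[{\bf [BKV]}] F. Binda, H. Kato and A. Vezzani, On the $p$-adic weight-monodromy conjecture for complete intersections in toric varieties, arXiv:2207.00369.
\item[{\bf [BK]}] S. Bloch and K. Kato, $L$-functions and Tamagawa numbers of motives, in {\it The Grothendieck Festschrift, Vol. I}, Birkh\"auser, 1990.
\item[{\bf [CI]}] R. Coleman and A. Iovita, The Frobenius and monodromy operators for curves and abelian varieties, Duke Math. J. 97 (1999).
\item[{\bf [Co]}] P. Colmez, Espaces de Banach de dimension finie, J. Inst. Math. Jussieu 1 (2002).
\item[{\bf [DLLZ]}] H. Diao, K.-W. Lan, R. Liu and X. Zhu, Logarithmic Riemann-Hilbert correspondences for rigid varieties, J. Amer. Math. Soc. 36 (2023).
\item[{\bf [Fa]}] L. Fargues, Groupes analytiques rigides $p$-divisibles, Math. Ann. 374 (2019).
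\item[{\bf [FF]}] L. Fargues and J.-M. Fontaine, Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique, Ast\'erisque 406 (2018).
\item[{\bf [FS]}] L. Fargues and P. Scholze, Geometrization of the local Langlands correspondence, arXiv:2102.13459.
\item[{\bf [Fo]}] J.-M. Fontaine, Presque $C_p$-repr\'esentations, Doc. Math., Extra Volume Kato (2003).
\item[{\bf [Ge]}] L. Gerth, A Dieudonn\'e theory for analytic $p$-divisible groups and applications to Shimura varieties, arXiv:2602.05764.
\item[{\bf [Gr]}] P. Griffiths, On the periods of certain rational integrals I, II, Ann. of Math. 90 (1969).
\item[{\bf [HK]}] S. Howe and C. Klevdal, Admissible pairs and $p$-adic Hodge structures I, arXiv:2308.11065, and III, arXiv:2603.22610.
\item[{\bf [It]}] K. Ito, Uniform local constancy of \'etale cohomology of rigid analytic varieties, arXiv:2008.07794.
\item[{\bf [Ka]}] N. Katz, Expos\'es XVIII and XX in {\it SGA 7 II}, Lecture Notes in Math. 340, Springer, 1973.
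\item[{\bf [LaZ]}] B. Lawrence and U. Zannier, On the $p$-adic distribution of torsion values for a section of an abelian scheme, Rend. Lincei Mat. Appl. 31 (2020).
\item[{\bf [Li]}] D. Lieberman, Higher Picard varieties, Amer. J. Math. 90 (1968).
\item[{\bf [LZ]}] R. Liu and X. Zhu, Rigidity and a Riemann-Hilbert correspondence for $p$-adic local systems, Invent. Math. 207 (2017).
\item[{\bf [MP]}] D. Maulik and B. Poonen, N\'eron-Severi groups under specialization, Duke Math. J. 161 (2012).
\item[{\bf [NN]}] J. Nekov\'a\v r and W. Nizio\l, Syntomic cohomology and $p$-adic regulators for varieties over $p$-adic fields, Algebra Number Theory 10 (2016).
\item[{\bf [NSZ]}] K.-H. Nguyen-Dang, X. Shen and H. Zhao, Rigid analytic 1-motives and conjugate uniformization of abeloid varieties, arXiv:2608.25424.
\item[{\bf [Po]}] G. Ponsinet, Universal norms and the Fargues-Fontaine curve, arXiv:2010.02292.
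\item[{\bf [RX]}] W. Raskind and X. Xarles, On $p$-adic intermediate Jacobians, arXiv:math/0601401.
\item[{\bf [Sc1]}] P. Scholze, Perfectoid spaces, Publ. Math. I.H.E.S. 116 (2012).
\item[{\bf [Sc2]}] P. Scholze, $p$-adic Hodge theory for rigid-analytic varieties, Forum Math. Pi 1 (2013); corrigendum, 4 (2016).
\item[{\bf [Sc3]}] P. Scholze, \'Etale cohomology of diamonds, arXiv:1709.07343.
\item[{\bf [Sh]}] K. Shimizu, A $p$-adic monodromy theorem for de Rham local systems, Compos. Math. 158 (2022); numbering as in arXiv:2003.10951.
\end{itemize}

\end{document}
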